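\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ba}{\mathcal{B}}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Failure of backward uniqueness]{Failure of backward uniqueness for the $p$-parabolic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a solution to
\[
\partial_t u-\Delta_p u=0,\qquad p>2,
\]
is determined by its values at a later time. We show that it is not. In every dimension there are two non-negative solutions with smooth, compactly supported initial values that are different before a given time and equal afterwards. Moreover, every compactly supported Lipschitz function of non-zero mass has an arbitrarily small smooth perturbation whose solution becomes exactly the Barenblatt solution in finite time.
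\end{abstract}

\maketitle

\section{Introduction}

A diffusion equation is usually solved forward in time, and the basic tool for this is the comparison principle. For the parabolic $p$-Laplacian it shows that a solution is determined by its initial and boundary values. It also underlies the equivalence of weak and viscosity solutions \cite{JLM01,Sil21}. It is equally natural to ask whether a solution is determined by its \emph{final} values. This property is called backward uniqueness. It holds for the heat equation. It fails when $1<p<2$, because solutions with zero lateral boundary values vanish in finite time. When $p>2$ there is no extinction, and as far as we know it has been open, even in one space dimension, whether two different solutions can merge. We prove that they can, and that this happens for a dense set of initial values.

To state the results, consider
\begin{equation}\label{eq:main}
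\partial_t u-\Delta_p u=0,\qquad \Delta_p u=\dv(|Du|^{p-2}Du),
\end{equation}
where $p>2$ and the space dimension $N\geq1$ is arbitrary. Given an open set $\Omega\subset\R^N$ and $T>0$, we construct two non-negative solutions $u,\tilde u$ with initial values in $C_0^\infty(\Omega)$ and zero lateral boundary values such that
\[
u(\cdot,t)\neq\tilde u(\cdot,t)\quad\text{for }0\le t<T,\qquad u(\cdot,T)=\tilde u(\cdot,T),
\]
see Theorem \ref{thm:backward}. This follows from a stronger statement about the Cauchy problem, Theorem \ref{thm:dense}. Let $u_0$ be a compactly supported Lipschitz function with mass $M\neq0$. Then there is a function $\rho\in C_0^\infty(\R^N)$, arbitrarily small and supported arbitrarily far away, such that the solution starting from $u_0+\rho$ is \emph{equal} to the Barenblatt solution of mass $M$ after a finite time. No symmetry is assumed. In particular, any two such data with the same mass can be perturbed slightly so that their solutions merge. Backward uniqueness also fails for sign-changing solutions of the porous medium equation, see Corollary \ref{cor:pme}.

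The mechanism is the degeneracy of the equation. A small function placed outside the support of a solution hardly moves until the free boundary reaches it. Thus the region ahead of the free boundary stores information and releases it at prescribed later times. In effect, a part of the initial datum acts as a boundary control on the rest of the solution, although the equation has no forcing term.

To make use of this, we linearize the equation at the Barenblatt solution. The adjoint of the linearized operator has explicit eigenfunctions in the whole space, and outside the support they are powers of $|x|$ times spherical harmonics. Hence finitely many moments of a perturbation can be cancelled by a function supported in a thin shell. Once the free boundary has crossed the shell, the remaining part of the perturbation dissipates quickly. The energy estimate alone shows that the linearization error is superlinear when $p>2$, so we need no regularity of the free boundary. One such step reduces the distance to the Barenblatt solution from $\delta$ to $\delta^{1+\eta}$ in time $(\log(1/\delta))^{-1/4}$. Infinitely many steps take only a finite time, and all the shells can be put in place at the start.

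Backward uniqueness for uniformly parabolic equations with sufficiently regular coefficients goes back to \cite{LM60}; see also \cite{BT73,Ghi86,ESS03}. It can fail for linear equations whose coefficients are only H\"older continuous \cite{Mil74}. For \eqref{eq:main} with $p>2$, the lower bounds of \cite{AR82} show that a non-trivial solution with zero lateral boundary values cannot merge with the zero solution. Extinction for $p<2$ is treated in \cite[Chapter VII]{DiB93}. Forward uniqueness and comparison are studied in \cite{DH89,Sil21}, and recently for Trudinger's equation in \cite{ALP26}. That non-negative solutions converge to the Barenblatt solution as $t\to\infty$ was proved in \cite{KV88}.

Several of our tools come from control theory. Cancelling low modes and then waiting for the high modes to decay is the strategy of Lebeau and Robbiano \cite{LR95}, and the moment method is due to Fattorini and Russell \cite{FR71}. Iterations on shrinking time intervals are used for nonlinear problems in \cite{LTT13,ACU22}. Control from a degenerate boundary point is studied in \cite{Gue14}. The closest work we know is \cite{Ges20}, which treats controllability near the Barenblatt solution of the one-dimensional porous medium equation. There the control is a forcing term, so backward uniqueness is not at issue. For the porous medium and fast diffusion equations, the polynomial structure of the linearization is known from \cite{Ang88,DM05,Sei14}.

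Section 2 collects the basic properties of solutions, and Section 3 treats the linearized equation. In Section 4 we make a solution that is close to the Barenblatt solution merge with it. The main theorems are deduced in Section 5.

\section{Preliminaries}

Throughout the paper $p>2$, $N\ge1$ and
\[
q:=\frac{p}{p-1}\in(1,2),\qquad \gamma:=\frac{p-1}{p-2},\qquad \lambda:=N(p-2)+p,\qquad F(\xi):=|\xi|^{p-2}\xi .
\]
We write $B_r=B_r(0)$ for balls in $\R^N$, $\|\cdot\|_r$ for the norm of $L^r(\R^N)$, $\Lip$ for the Lipschitz constant in the space variable, and $u(t)=u(\cdot,t)$. We set $\|\rho\|_{C^n}:=\sum_{i\le n}\|D^i\rho\|_\infty$. The \emph{mass} of a function is its integral over $\R^N$. Unless stated otherwise, the positive constants $c$ and $C$ depend only on $N$ and $p$.

\begin{defn}[Solution]
A function $u\in C([t_1,t_2];L^2(\R^N))\cap L^p(t_1,t_2;W^{1,p}(\R^N))$ is a \emph{solution} to \eqref{eq:main} if
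\[
\int_{t_1}^{t_2}\!\!\int_{\R^N}-u\,\partial_t\varphi+F(Du)\cdot D\varphi\,dx\,dt=0
\]
for all $\varphi\in C_0^\infty(\R^N\times(t_1,t_2))$. A function $u_0:\R^N\to\R$ is \emph{admissible} if it is Lipschitz continuous and compactly supported.
\end{defn}

For admissible $u_0$ there is exactly one solution $u(t)=S(t)u_0$, $t\ge0$, with $u(0)=u_0$. We only consider solutions with admissible initial values. They are continuous, and hence they are also viscosity solutions \cite{JLM01,Sil21}.

\begin{lem}\label{lem:basic}
Let $u(t)=S(t)u_0$ and $\tilde u(t)=S(t)\tilde u_0$, where $u_0$ and $\tilde u_0$ are admissible.
\begin{enumerate}
\item[(i)] The map $S(t)$ preserves order and mass, and it is a contraction in $L^r(\R^N)$ for $1\le r\le\infty$. Moreover, $\inf u_0\le u\le\sup u_0$, $\Lip u(t)\le\Lip u_0$, $\partial_tu\in L^2(\R^N\times(0,\infty))$, and the support of $u$ is bounded on bounded time intervals.
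\item[(ii)] If $u_0\in C_0^\infty(\R^N)$, then $\|u(t)-u_0\|_2\le t\|\Delta_pu_0\|_2$.
\item[(iii)] Suppose that $u_0$ equals a constant $k$ in $B_d(x_0)$ and that $|u_0-k|\le H$ in $\R^N$. Then $u(x_0,t)=k$ for $0\le t\le c_1d^pH^{2-p}$, where $c_1=c_1(N,p)>0$.
\item[(iv)] If $|Du||D\tilde u|=0$ a.e.\ in $\R^N\times(0,T)$, then $S(t)(u_0+\tilde u_0)=u(t)+\tilde u(t)$ for $0\le t\le T$.
\end{enumerate}
\end{lem}

\begin{proof}
The semigroup $S$ is the gradient flow of $\frac1p\int|Du|^p\,dx$ in $L^2(\R^N)$. This gives (ii) and the claim about $\partial_tu$, see \cite[Chapter III]{Bre73}. For order preservation, the maximum principle and the contraction property, see \cite{BC91}. The Lipschitz bound follows by applying the $L^\infty$ contraction to translates of $u_0$.

For (iii), let $c_1:=\lambda^{-1}((p-2)/p)^{p-1}$ and $T:=c_1d^pH^{2-p}$. The function
\[
\big(c_1|x-x_0|^p/(T-t)\big)^{1/(p-2)}
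\]
solves \eqref{eq:main} for $t<T$, vanishes at $x_0$, and dominates $\pm(u-k)$ on the parabolic boundary of $B_d(x_0)\times(0,T)$. The comparison principle gives (iii). It follows that the support stays bounded and hence that mass is conserved. Finally, in (iv) we have $F(Du+D\tilde u)=F(Du)+F(D\tilde u)$ almost everywhere.
\end{proof}

\subsection*{Self-similar variables}
Let $c_*:=\lambda^{-1/(p-2)}$. The change of variables
\begin{equation}\label{eq:change}
u(x,t)=c_*e^{-Ns}v(y,s),\qquad y=e^{-s}x,\qquad t=e^{\lambda s},
\end{equation}
transforms \eqref{eq:main} into the autonomous equation
\begin{equation}\label{eq:v}
\partial_sv=\dv\big(F(Dv)+yv\big).
\end{equation}
By a solution to \eqref{eq:v} we mean a function obtained in this way. It has the regularity given in Lemma \ref{lem:basic}(i), and $\Lip v(s)\le e^{(N+1)s}\Lip v(0)$ for $s\geq0$. The function
\[
V(y):=\Big(\frac{p-2}{p}\,(1-|y|^q)_+\Big)^{\gamma}
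\]
satisfies $F(DV)=-yV$, so it is a stationary solution to \eqref{eq:v}. It corresponds to the \emph{Barenblatt solution}
\[
\Ba(x,t):=c_*t^{-N/\lambda}V(t^{-1/\lambda}x),
\]
whose mass we denote by $M_*$. The Barenblatt solution of mass $M\in\R$ is
\[
\Ba_M(x,t):=\mu\Ba(x,|\mu|^{p-2}t),\qquad \mu=M/M_*,
\]
with $\Ba_0:=0$. These functions increase with $M$.

The next lemma says that a small tail outside the support of $V$ is overtaken by the free boundary.

\begin{lem}\label{lem:support}
There is $C_1=C_1(p)$ with the following property. Let $v$ be a solution to \eqref{eq:v} such that $\spt v(0)\subset\overline B_{1+d}$ and $|v|\le\epsilon$ in $\{|y|\ge1\}\times[0,h]$. If $b:=C_1\epsilon^{1/\gamma}\le1/(4N)$, then
\[
\spt v(s)\subset\overline B_{1+b+(d-s/2)_+}\quad\text{for }0\le s\le h .
\]
\end{lem}

\begin{proof}
Define $a>0$ by $\gamma(a\gamma)^{p-2}=1/4$ and let $C_1:=a^{-1/\gamma}$, so that $ab^\gamma=\epsilon$. For $r=|y|\ge1$ set
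\[
W:=a\xi^\gamma,\qquad \xi:=\big(1+b+(d-s/2)_+-r\big)_+ .
\]
Since $(\gamma-1)(p-1)=\gamma$, the field $F(DW)=-(a\gamma)^{p-1}\xi^\gamma y/r$ is Lipschitz continuous. Almost everywhere we have
\[
\partial_sW-\dv\big(F(DW)+yW\big)\ge a\gamma\xi^{\gamma-1}\Big(r-\frac12-\frac14-\frac{N\xi}{\gamma}\Big).
\]
The right-hand side is non-negative where $\xi\le b$, that is, where $W\le\epsilon$. The function $\varphi:=(v-W)_+$ vanishes where $W\ge\epsilon$. In particular it vanishes for $r=1$, and it also vanishes for $s=0$. Testing with $\varphi$ in $\{r>1\}$ and using the monotonicity of $F$, we get
\[
\frac{d}{ds}\int_{\{r>1\}}\varphi^2\,dy\le N\int_{\{r>1\}}\varphi^2\,dy .
\]
Hence $v\le W$. The same argument applies to $-v$.
\end{proof}

\section{The linearized equation}

Let $v$ be a solution to \eqref{eq:v} and set $z:=v-V$. We write $r=|y|$, $\omega=y/r$ and $\sigma=1-r^q$. Since $|DV|^{p-2}=(rV)^{2-q}$, the derivative of $F$ at $DV$ is the matrix
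\[
A:=DF(DV)=\frac{p-2}{p}\,r^{2-q}\sigma_+\big(I+(p-2)\,\omega\otimes\omega\big).
\]
It vanishes outside $B_1$. We have
\begin{equation}\label{eq:z}
\partial_sz=\dv(ADz+yz+\Rm),\qquad \Rm:=F(DV+Dz)-F(DV)-ADz .
\end{equation}
We first bound the remainder $\Rm$ by the dissipation
\[
E:=\big(F(DV+Dz)-F(DV)\big)\cdot Dz .
\]
The energy estimate will give $\iint E\lesssim\|z(0)\|_2^2$. Since $2/q>1$, the next lemma then shows that the remainder is of higher order.

\begin{lem}\label{lem:remainder}
We have $ADz\cdot Dz\le CE$ and $|\Rm|\le CE^{1/q}$.
\end{lem}

\begin{proof}
The inequality $(F(a)-F(b))\cdot(a-b)\ge\frac12(|a|^{p-2}+|b|^{p-2})|a-b|^2$ gives
\[
E\ge c\,(|DV|+|Dz|)^{p-2}|Dz|^2 .
\]
This proves the first claim. If $|Dz|\ge|DV|/2$, then $|\Rm|\le C|Dz|^{p-1}\le CE^{1/q}$. Otherwise Taylor's formula yields
\[
|\Rm|\le C|DV|^{p-3}|Dz|^2=C\Big(\frac{|Dz|}{|DV|}\Big)^{2/p}\big(|DV|^{p-2}|Dz|^2\big)^{1/q}\le CE^{1/q}.\qedhere
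\]
\end{proof}

Fix an orthonormal basis of $L^2(\mathbb S^{N-1})$ consisting of real spherical harmonics $Y$, and let $l=l(Y)$ be the degree of $Y$. When $N=1$, the basis consists of an even function with $l=0$ and an odd function with $l=1$. Let $\kappa=\kappa(Y)$ be zero if $l=0$, and otherwise the positive root of
\begin{equation}\label{eq:indicial}
(p-1)\kappa(\kappa+N-q)=l(l+N-2).
\end{equation}
Then $cl\le\kappa\le Cl$. Moreover, $\kappa=q-1$ if $l=1$, and $\kappa\ge q-1$ if $l\ge1$. In $B_1$ we define
\[
\Lo\psi:=\dv(AD\psi)\qquad\text{and}\qquad \psi_j=\psi_{Y,j}:=r^\kappa\sigma^jY(\omega),\quad j=0,1,2,\dots
\]

\begin{lem}\label{lem:triangular}
Let $\nu_j:=(p-2)\big(qj^2+(2\kappa+N)j+\kappa\big)$ and $\psi_{-1}:=0$. Then in $B_1\setminus\{0\}$
\begin{equation}\label{eq:triangular}
\Lo\psi_j=(p-2)qj^2\psi_{j-1}-\nu_j\psi_j,\qquad y\cdot D\psi_j=(\kappa+qj)\psi_j-qj\psi_{j-1}.
\end{equation}
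If $\psi$ is a finite linear combination of the functions $\psi_{Y,j}$, and $z$ is either Lipschitz continuous or another such combination, then
\begin{equation}\label{eq:parts}
\int_{B_1}AD\psi\cdot Dz\,dy=-\int_{B_1}z\,\Lo\psi\,dy .
\end{equation}
\end{lem}

\begin{proof}
Let $\psi=r^\kappa g(\sigma)Y$. Using polar coordinates, \eqref{eq:indicial} and $r\partial_r\sigma=-q(1-\sigma)$, we find
\begin{align*}
\Lo\psi&=\frac{p-2}{p}\Big((p-1)r^{1-N}\partial_r\big(r^{N+1-q}\sigma\,\partial_r\psi\big)-l(l+N-2)r^{-q}\sigma\psi\Big)\\
&=(p-2)\,r^\kappa Y\Big(q\sigma(1-\sigma)g''+\big(q(1-\sigma)-(2\kappa+N)\sigma\big)g'-\kappa g\Big)
\end{align*}
and $y\cdot D\psi=r^\kappa Y(\kappa g-q(1-\sigma)g')$. Taking $g=\sigma^j$ gives \eqref{eq:triangular}.

For \eqref{eq:parts}, note that $D\psi=O(r^{q-2})$ at the origin. Thus $D\psi$ is integrable and $AD\psi$ is bounded. We integrate by parts in $B_1\setminus B_\epsilon$. There is no contribution from $\partial B_1$ because $A$ vanishes there. The contribution from $\partial B_\epsilon$ tends to zero when $N\ge2$. It also tends to zero when $N=1$, because then $AD\psi$ is continuous at the origin.
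\end{proof}

Next we construct eigenfunctions of the adjoint operator. Set
\[
\alpha_j=\alpha_{Y,j}:=\nu_j+\kappa+qj,\qquad \beta_j:=(p-2)qj^2+qj .
\]
Then $\alpha_j\ge0$, $\alpha_{j+1}-\alpha_j\ge1$, and $\beta_j\ge1$ for $j\ge1$. We define
\begin{equation}\label{eq:Phi}
\Phi_j=\Phi_{Y,j}:=
\begin{cases}
\displaystyle\sum_{i=0}^j\Big(\prod_{k=1}^i\frac{\alpha_{k-1}-\alpha_j}{\beta_k}\Big)\psi_i, & r\le1,\\[3mm]
r^{\alpha_j}Y(\omega), & r\ge1 .
\end{cases}
\end{equation}
Both expressions equal $Y$ on $\partial B_1$, so $\Phi_j$ is locally Lipschitz continuous away from the origin.

For an integer $K\ge2$ we put
\[
\I_K:=\{(Y,j):\ l(Y)<K^2,\ 0\le j<K\},\qquad w:=K^{-3}.
\]
The symbol $\Gamma$ stands for a quantity of the form $K^{CK}$, where $C$ may change from one occurrence to the next. The set $\I_K$ has at most $K^C$ elements, and on it $\kappa\le CK^2$, $\beta_j\le CK^2$ and $\alpha_j\le CK^3$. We also recall that $\|Y\|_{C^n}\le K^{C(N,n)}$ when $l(Y)<K^2$.

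\begin{lem}\label{lem:Phi}
Let $\Phi=\Phi_{Y,j}$ and $\alpha=\alpha_{Y,j}$. Every admissible $z$ satisfies
\begin{equation}\label{eq:adjoint}
\int_{\R^N}(ADz+yz)\cdot D\Phi\,dy=\alpha\int_{\R^N}z\Phi\,dy .
\end{equation}
If $(Y,j)\in\I_K$, then in $\overline B_{1+5w}$ we have
\begin{equation}\label{eq:Phibound}
|\Phi|+|D\Phi|\le\Gamma\quad\text{if }l=0,\qquad |\Phi|+r|D\Phi|\le\Gamma r^{q-1}\quad\text{if }l\ge1 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:triangular}, $(\Lo-y\cdot D)\psi_i=\beta_i\psi_{i-1}-\alpha_i\psi_i$. The coefficients in \eqref{eq:Phi} are chosen so that this gives $(\Lo-y\cdot D)\Phi=-\alpha\Phi$ in $B_1$. Outside $B_1$ we have $A=0$ and $y\cdot D\Phi=\alpha\Phi$. Together with \eqref{eq:parts}, these identities yield \eqref{eq:adjoint}. The coefficients in \eqref{eq:Phi} are bounded by $(CK^3)^K$, and $r^\alpha\le C$ for $r\le1+5w$. Since $\kappa\ge q-1$ when $l\geq 1$, the bounds \eqref{eq:Phibound} follow.
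\end{proof}

The following Poincar\'e inequality says that a function with small moments dissipates at the rate $K^2$.

\begin{lem}\label{lem:poincare}
If $z$ is Lipschitz continuous in $B_1$, then
\[
\int_{B_1}z^2\,dy\le\frac{C}{K^2}\int_{B_1}ADz\cdot Dz\,dy+\Gamma\max_{(Y,j)\in\I_K}\Big|\int_{B_1}z\,\Phi_{Y,j}\,dy\Big|^2 .
\]
\end{lem}

\begin{proof}
Denote the inner product of $L^2(B_1)$ by $\langle\cdot,\cdot\rangle$. For each $Y$, let $e_{Y,0},e_{Y,1},\dots$ be the Gram--Schmidt orthonormalization of $\psi_{Y,0},\psi_{Y,1},\dots$. By the Weierstrass theorem, the functions $e_{Y,j}$ form an orthonormal basis of $L^2(B_1)$. By Lemma \ref{lem:triangular}, the operator $\Lo$ is symmetric and triangular on the span of the $\psi_{Y,j}$, so $\Lo e_{Y,j}=-\nu_je_{Y,j}$.

Let $z'$ be a finite partial sum of the expansion of $z$. Expanding the non-negative quantity $\int AD(z-z')\cdot D(z-z')\,dy$ with the help of \eqref{eq:parts}, we obtain
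\[
\sum_{Y,j}\nu_j\langle z,e_{Y,j}\rangle^2\le\int_{B_1}ADz\cdot Dz\,dy .
\]
Outside $\I_K$ we have $\nu_j\ge c(j^2+l)\ge cK^2$. It therefore suffices to show that for $(Y,j)\in\I_K$ the function $e_{Y,j}$ is a linear combination of $\Phi_{Y,0},\dots,\Phi_{Y,j}$ with coefficients bounded by $\Gamma$.

Write $e_{Y,j}=r^\kappa g(\sigma)Y$, where $g$ is a polynomial of degree less than $K$. Since $\kappa\le CK^2$,
\[
1=\frac1q\int_0^1(1-\sigma)^{(2\kappa+N)/q-1}g(\sigma)^2\,d\sigma\ge c\int_0^{K^{-2}}g(\sigma)^2\,d\sigma .
\]
The orthonormal Legendre polynomials on $(0,1)$ of degree less than $K$ have coefficients bounded by $C^K$. Expanding $g(K^{-2}\,\cdot)$ in these polynomials shows that the coefficients of $g$ are bounded by $\Gamma$. Thus $e_{Y,j}$ is a combination of $\psi_0,\dots,\psi_j$ with coefficients bounded by $\Gamma$.

Finally, the first line of \eqref{eq:Phi} is Newton's interpolation formula with the nodes $\alpha_0,\alpha_1,\dots$. The formula for divided differences inverts it:
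\[
\psi_i=\prod_{k=1}^i(-\beta_k)\ \sum_{m=0}^i\ \Phi_m\prod_{\substack{0\le k\le i\\ k\ne m}}\frac{1}{\alpha_m-\alpha_k}\qquad\text{in }B_1 .
\]
These coefficients are bounded by $(CK^2)^K$.
\end{proof}

We now show that the moments can be prescribed by a function supported outside $\overline B_1$.

\begin{lem}\label{lem:moments}
Let $z_0\in L^2(\R^N)$ be supported in $\overline B_{1+w}$. Then there is $\rho\in C_0^\infty(B_{1+3w}\setminus\overline B_{1+2w})$ such that
\begin{equation}\label{eq:cancel}
\int_{\R^N}(z_0+\rho)\,\Phi_{Y,j}\,dy=0\quad\text{for all }(Y,j)\in\I_K,
\end{equation}
and for every $n\in\mathbb N$
\begin{equation}\label{eq:rhobound}
\|\rho\|_{C^n}\le K^{C(N,p,n)K}\|z_0\|_2 .
\end{equation}
\end{lem}

\begin{proof}
The interval $(\log(1+2w),\log(1+3w))$ has length at least $w/2$. By translating and scaling the function $\exp(-1/(\xi(1-\xi)))$, $0<\xi<1$, we find a smooth $\chi\ge0$ with compact support in this interval such that
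\[
\int_\R\chi\,d\xi=1,\qquad |\chi^{(i)}|\le(C/w)^{i+1}(i!)^2\quad\text{for all }i .
\]
Set $\hat\chi(\alpha):=\int\chi(\xi)e^{\alpha\xi}\,d\xi$. Then $\hat\chi(\alpha)\ge1$ for $\alpha\ge0$. For each $Y$ with $l<K^2$, let $Q_Y$ be the polynomial of degree less than $K$ such that
\[
Q_Y(\alpha_j)\,\hat\chi(\alpha_j)=-\int_{\R^N}z_0\,\Phi_{Y,j}\,dy,\qquad j=0,\dots,K-1 .
\]
By \eqref{eq:Phibound}, the right-hand side is bounded by $\Gamma\|z_0\|_2$. The nodes lie in $[0,CK^3]$ and their mutual distances are at least one. Hence Lagrange's formula shows that the coefficients of $Q_Y$ are bounded by $\Gamma\|z_0\|_2$. Define
\[
f_Y:=Q_Y\Big(-\frac{d}{d\xi}\Big)\chi,\qquad \rho(y):=r^{-N}\sum_{l(Y)<K^2}f_Y(\log r)\,Y(\omega).
\]
Only the derivatives of $\chi$ of order less than $K+n$ enter $\|\rho\|_{C^n}$, and \eqref{eq:rhobound} follows. By orthogonality and integration by parts,
\[
\int_{\R^N}\rho\,\Phi_{Y,j}\,dy=\int_\R f_Y(\xi)e^{\alpha_j\xi}\,d\xi=Q_Y(\alpha_j)\,\hat\chi(\alpha_j),
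\]
which is \eqref{eq:cancel}.
\end{proof}

\section{Solutions merge with the Barenblatt solution}

We show that a solution which is close to $\Ba$ can be made equal to $\Ba$ by changing its initial values outside its support. The key is the following single step. To a small number $\delta>0$ we associate the parameters
\begin{equation}\label{eq:parameters}
L:=\log(1/\delta),\qquad K:=\lceil L^{3/4}\rceil,\qquad w:=K^{-3},\qquad h:=L^{-1/4}.
\end{equation}
They are chosen so that the cost $K^{CK}$ is negligible while the decay $e^{-cK^2h}$ is very fast. Indeed, for any fixed $C,\epsilon>0$ and all sufficiently small $\delta$,
\begin{equation}\label{eq:small}
K^{CK}\le\delta^{-\epsilon},\qquad \delta^\epsilon\le w\le h/16,\qquad K^2h\ge L^{5/4}.
\end{equation}
We also fix the exponent
\[
\eta:=\min\Big\{\frac{1}{8\gamma(N+2)},\ \frac{(q-1)(p-2)}{8p}\Big\}>0 .
\]

\begin{lem}\label{lem:step}
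Let $\Lambda\ge1$ and let $\delta>0$ be sufficiently small, depending only on $N$, $p$ and $\Lambda$. Suppose that $\|z_0\|_2\le\delta$ and $\spt z_0\subset\overline B_{1+w}$, and let $\rho$ be the function from Lemma \ref{lem:moments}. Let $v$ be a solution to \eqref{eq:v} such that
\[
\Lip v(0)\le\Lambda,\qquad \spt v(0)\subset\overline B_{1+4w},\qquad \|v(0)-V-z_0-\rho\|_2\le\delta^{p/2}.
\]
Then
\begin{equation}\label{eq:gain}
\|v(h)-V\|_2\le\delta^{1+\eta}
\end{equation}
and
\begin{equation}\label{eq:sptstep}
\spt v(s)\subset\overline B_{1+\delta^{4\eta}+(4w-s/2)_+}\quad\text{for }0\le s\le h .
\end{equation}
\end{lem}

\begin{proof}
In this proof the constant in $\Gamma=K^{CK}$ may also depend on $\Lambda$. We use \eqref{eq:small} without further mention. Set $z:=v-V$.

\textbf{(Step 1)} We estimate the energy and the support. By \eqref{eq:rhobound} we have $\|z(0)\|_2\le\Gamma\delta$. Testing \eqref{eq:z} with $z$ gives
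\[
\frac12\frac{d}{ds}\|z\|_2^2+\int_{\R^N}E\,dy=\frac N2\|z\|_2^2 .
\]
Since $h\le1$, it follows that
\begin{equation}\label{eq:energy}
\sup_{0\le s\le h}\|z(s)\|_2^2+\int_0^h\!\!\int_{\R^N}E\,dy\,ds\le\Gamma\delta^2 .
\end{equation}
Moreover, $\Lip z(s)\le C\Lambda$. The elementary inequality
\[
\|z\|_\infty\le C(\Lip z)^{N/(N+2)}\|z\|_2^{2/(N+2)}
\]
therefore yields
\begin{equation}\label{eq:sup}
|z|\le\delta^{1/(N+2)}\quad\text{in }\R^N\times[0,h].
\end{equation}
Since $v=z$ outside $B_1$, we may apply Lemma \ref{lem:support} with $\epsilon=\delta^{1/(N+2)}$ and $d=4w$. Here $b\le C_1\delta^{8\eta}\le\delta^{4\eta}$, so \eqref{eq:sptstep} holds. In particular $z(s)$ is supported in $\overline B_{1+5w}$, and so is $\Rm(s)$. Lemma \ref{lem:remainder}, H\"older's inequality and \eqref{eq:energy} now give
\begin{equation}\label{eq:Rbound}
\int_0^h\!\!\int_{\R^N}|\Rm|\,dy\,ds\le\Gamma\delta^{2/q}=\Gamma\delta^{1+(p-2)/p}.
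\end{equation}

\textbf{(Step 2)} We show that the moments of $z$ stay small. Let $(Y,j)\in\I_K$, $\Phi=\Phi_{Y,j}$ and $\alpha=\alpha_{Y,j}$. The gradient of $\Phi$ may be unbounded at the origin, so we cut $\Phi$ off at the radius
\[
r_0:=\delta^{(p-2)/(2p)} .
\]
If $l=0$, let $\phi:=0$. If $l\ge1$, let $\phi:=\zeta\Phi$, where $\zeta\in C_0^\infty(B_{2r_0})$, $0\le\zeta\le1$, $\zeta=1$ in $B_{r_0}$ and $|D\zeta|\le C/r_0$. Set $\psi:=\Phi-\phi$. By \eqref{eq:Phibound} we have $|D\psi|\le\Gamma/r_0$ in $\overline B_{1+5w}$, and $|\phi|+r|D\phi|\le\Gamma r^{q-1}$. Since $|A|\le Cr^{2-q}$, this implies
\begin{equation}\label{eq:phismall}
\int_{\R^N}\phi^2+(y\cdot D\phi)^2+AD\phi\cdot D\phi\,dy\le\Gamma\int_0^{2r_0}r^{N+q-3}\,dr\le\Gamma r_0^{q-1}.
\end{equation}

Let $m(s):=\int z(s)\psi\,dy$. Testing \eqref{eq:z} with $\psi$ and using \eqref{eq:adjoint}, we get
\[
m'+\alpha m=\int_{\R^N}-\alpha z\phi+(ADz+yz)\cdot D\phi-\Rm\cdot D\psi\,dy=:g .
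\]
By the Cauchy--Schwarz inequality, Lemma \ref{lem:remainder}, \eqref{eq:energy}, \eqref{eq:Rbound} and \eqref{eq:phismall},
\[
\int_0^h|g|\,ds\le\Gamma\delta r_0^{(q-1)/2}+\Gamma\delta^{1+(p-2)/p}r_0^{-1}\le\Gamma\delta^{1+2\eta}.
\]
The same estimates give $|\int z(s)\phi\,dy|\le\Gamma\delta^{1+2\eta}$ for every $s\in[0,h]$. At the initial time, \eqref{eq:cancel} and the assumption on $v(0)$ imply
\[
\Big|\int_{\R^N}z(0)\Phi\,dy\Big|\le\Gamma\delta^{p/2}\le\Gamma\delta^{1+2\eta}.
\]
Since $\alpha\ge0$, we have $|m(s)|\le|m(0)|+\int_0^h|g|\,ds$. Altogether,
\[
\Big|\int_{\R^N}z(s)\Phi\,dy\Big|\le\Gamma\delta^{1+2\eta}\quad\text{for }0\le s\le h .
\]

When $s\ge h/2\ge8w$, the part of $\spt z(s)$ outside $B_1$ has measure at most $C\delta^{4\eta}$ by \eqref{eq:sptstep}. Hence it contributes at most $\Gamma\delta^{2\eta}\|z(s)\|_2$ to the last integral. We conclude that
\begin{equation}\label{eq:lowmodes}
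\max_{(Y,j)\in\I_K}\Big|\int_{B_1}z(s)\,\Phi_{Y,j}\,dy\Big|\le\Gamma\delta^{1+2\eta}\quad\text{for }h/2\le s\le h .
\end{equation}

\textbf{(Step 3)} We prove the decay. Lemma \ref{lem:poincare} only controls $z$ in $B_1$. To treat the rest, we use the inward drift in \eqref{eq:z} and the weight
\[
\Theta:=1+\frac{(r-1)_+}{w},\qquad J(s):=\int_{\R^N}z(s)^2\,\Theta\,dy .
\]
We have $1\le\Theta\le6$ on the support of $z$. Testing \eqref{eq:z} with $z\Theta$, and recalling that $V=0$ outside $B_1$, we obtain
\[
\frac12J'=-\int_{\R^N}E\,\Theta\,dy+\frac N2J-\int_{\{r>1\}}zF(Dz)\cdot D\Theta+\frac{r}{2w}z^2\,dy .
\]
In $\{r>1\}$ we have $E=|Dz|^p$. There Young's inequality and \eqref{eq:sup} give
\[
|zF(Dz)\cdot D\Theta|\le|Dz|^p+w^{-p}|z|^p\le E\,\Theta+z^2 .
\]
Therefore
\[
\frac12J'\le-\int_{B_1}E\,dy-\Big(\frac{K^3}{2}-1\Big)\int_{\{r>1\}}z^2\,dy+\frac N2J .
\]
For $h/2\le s\le h$, Lemmas \ref{lem:remainder} and \ref{lem:poincare} and \eqref{eq:lowmodes} imply
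\[
\int_{B_1}E\,dy\ge cK^2\int_{B_1}z^2\,dy-\Gamma\delta^{2+4\eta}.
\]
Since $K$ is large, we arrive at
\[
J'\le-cK^2J+\Gamma\delta^{2+4\eta}\quad\text{a.e.\ in }(h/2,h).
\]
By \eqref{eq:energy} we have $J(h/2)\le\Gamma\delta^2$. Hence
\[
\|z(h)\|_2^2\le J(h)\le\Gamma\delta^2e^{-cL^{5/4}/2}+\Gamma\delta^{2+4\eta}\le\delta^{2+2\eta}.
\]
This is \eqref{eq:gain}.
\end{proof}

We now iterate Lemma \ref{lem:step}. The correction needed in each step is added at the initial time. It is so small that it stays almost unchanged, and separated from the rest of the solution, until its turn comes.

\begin{thm}\label{thm:local}
Let $p>2$, $\Lambda\ge1$, $n\ge2$ and $0<\varepsilon<1$. There are $\delta_*,w_*>0$, depending only on $N$, $p$, $\Lambda$, $n$ and $\varepsilon$, with the following property. Let $0\le t_*\le1$, let $u_*$ be admissible, and suppose that $u(t):=S(t-t_*)u_*$ satisfies
\[
\Lip u(1)\le\Lambda,\qquad \|u(1)-\Ba(1)\|_2\le\delta_*,\qquad \spt u(t)\subset\overline B_{1+w_*}\ \text{ for }t_*\le t\le1 .
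\]
Then there is $\rho\in C_0^\infty(B_{1+\varepsilon}\setminus\overline B_1)$ with $\|\rho\|_{C^n}\le\varepsilon$ such that
\[
S(t-t_*)(u_*+\rho)=\Ba(t)\quad\text{for all }t\ge1+\varepsilon .
\]
\end{thm}

\begin{proof}
\textbf{(Step 1)} We fix the parameters. Let $\delta_0>0$ be small, and set $\delta_{k+1}:=\delta_k^{1+\eta}$. Let $K_k$, $w_k$ and $h_k$ be associated to $\delta_k$ by \eqref{eq:parameters}. Define
\[
s_0:=0,\qquad s_{k+1}:=s_k+h_k,\qquad R_k:=e^{s_k},\qquad t_k:=e^{\lambda s_k}.
\]
Since $h_k=(1+\eta)^{-k/4}h_0$, these sequences have finite limits $s_\infty$, $R_\infty$ and $t_\infty$. We take $\delta_0$ so small that
\[
R_\infty<t_\infty<1+\varepsilon\qquad\text{and}\qquad\sum_k\delta_k^{1/2}\le\varepsilon .
\]
Below we impose finitely many further smallness conditions on $\delta_k$. None of them depends on $k$ or $u$, so they all hold if $\delta_0$ is small enough. Set $\delta_*:=c_*\delta_0$ and $w_*:=w_0$.

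We will construct $\rho_k\in C_0^\infty(\R^N)$ such that
\begin{equation}\label{eq:rhok}
\spt\rho_k\subset\{R_k(1+2w_k)\le|x|\le R_k(1+3w_k)\},\qquad \|\rho_k\|_{C^m}\le K_k^{C(N,p,m)K_k}\delta_k
\end{equation}
for all $m$. In particular, $\|\rho_k\|_{C^n}\le\delta_k^{1/2}$. Write
\[
u_k(t):=S(t-t_*)(u_*+\rho_0+\dots+\rho_{k-1}),
\]
and let $v_k$ correspond to $u_k$ by \eqref{eq:change}. We claim that the construction can be made so that
\begin{enumerate}
\item[(a)] $\|v_k(s_k)-V\|_2\le\delta_k$,
\item[(b)] $\spt u_k(t)\subset\overline B_{R_k(1+w_k)}$ for $t_*\le t\le t_k$,
\item[(c)] $\Lip u_k(t_k)\le\Lambda+\sum_{i<k}\delta_i^{1/2}$.
\end{enumerate}
For $k=0$ these are the assumptions of the theorem.

\textbf{(Step 2)} Suppose that (a)--(c) hold for some $k$. Apply Lemma \ref{lem:moments} with $K=K_k$ to $z_0:=v_k(s_k)-V$, and call the resulting function $\hat\rho$. Then
\[
\rho_k(x):=c_*R_k^{-N}\hat\rho(x/R_k)
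\]
satisfies \eqref{eq:rhok}. Let $U(t):=S(t-t_*)\rho_k$. By Lemma \ref{lem:basic}(iii), up to the time $t_k\le2$ the support of $U$ spreads by at most $C\delta_k^{(p-2)/(2p)}<w_k/2$. Thus
\[
\spt U(t)\subset\{R_k(1+w_k)<|x|<R_k(1+4w_k)\}\quad\text{for }t_*\le t\le t_k .
\]
By (b) and Lemma \ref{lem:basic}(iv), it follows that
\begin{equation}\label{eq:superposition}
u_{k+1}(t)=u_k(t)+U(t)\quad\text{for }t_*\le t\le t_k .
\end{equation}
Moreover, Lemma \ref{lem:basic}(ii) gives
\[
\|U(t_k)-\rho_k\|_2\le C\|\rho_k\|_{C^2}^{p-1}\le K_k^{CK_k}\delta_k^{p-1}.
\]
Since $p-1>p/2$, we obtain
\[
\|v_{k+1}(s_k)-V-z_0-\hat\rho\|_2\le\delta_k^{p/2},\qquad \spt v_{k+1}(s_k)\subset\overline B_{1+4w_k}.
\]

By \eqref{eq:superposition} we also have $\Lip u_{k+1}(t_k)\le\Lip u_k(t_k)+\delta_k^{1/2}$. This gives (c) for $k+1$, because the Lipschitz constant does not increase in time. It also shows that
\[
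\Lip v_{k+1}(s_k)\le\Lambda':=c_*^{-1}2^{N+1}(\Lambda+1).
\]
We may therefore apply Lemma \ref{lem:step}, with $\Lambda'$ in place of $\Lambda$, to the solution $s\mapsto v_{k+1}(s_k+s)$. The estimate \eqref{eq:gain} is (a) for $k+1$.

It remains to check (b) for $k+1$. For $t\le t_k$, the support of $u_{k+1}(t)$ lies in the closed ball of radius $R_k(1+4w_k)\le R_{k+1}$. For $t=e^{\lambda(s_k+s)}$ with $0\le s\le h_k$, by \eqref{eq:sptstep} it lies in the closed ball of radius
\[
R_ke^s\big(1+\delta_k^{4\eta}+(4w_k-s/2)_+\big).
\]
If $s\le8w_k$, this radius is at most $R_ke^{13w_k}\le R_{k+1}$. If $s\ge8w_k$, it is at most $R_{k+1}(1+\delta_k^{4\eta})\le R_{k+1}(1+w_{k+1})$, since $w_{k+1}\ge cw_k$. The induction is complete.

\textbf{(Step 3)} Set $\rho:=\sum_k\rho_k$. For each $m$, \eqref{eq:rhok} gives $\|\rho_k\|_{C^m}\le\delta_k^{1/2}$ for all large $k$. Hence $\rho$ is smooth. It is supported in $\{1+2w_0\le|x|\le R_\infty\}$, and $\|\rho\|_{C^n}\le\varepsilon$. For $t\ge t_\infty$ and every $k$, the $L^2$ contraction and (a) yield
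\begin{align*}
\|S(t-t_*)(u_*+\rho)-\Ba(t)\|_2&\le\sum_{i\ge k}\|\rho_i\|_2+\|u_k(t_k)-\Ba(t_k)\|_2\\
&\le C\sum_{i\ge k}\delta_i^{1/2}+C\delta_k .
\end{align*}
The right-hand side tends to zero as $k\to\infty$.
\end{proof}

\begin{rem}
We may take $t_*=1$ and $u_*=\Ba(1)+\varphi$, where $\varphi\in C_0^\infty(B_1)$ is any function with small $C^1$ norm. Thus the profile $\Ba(1+\varepsilon)$ has infinitely many preimages under $S(\varepsilon)$, and their values in $B_1$ can be prescribed freely near $\Ba(1)$.
\end{rem}

\section{Failure of backward uniqueness}

We first show that every solution of mass $M_*$ eventually satisfies the assumptions of Theorem \ref{thm:local} after scaling. For $T>0$ we write
\[
u^T(x,t):=T^{N/\lambda}u(T^{1/\lambda}x,Tt).
\]
This scaling preserves \eqref{eq:main} and leaves $\Ba$ invariant. Moreover, $u^T(1)=c_*v(s)$ when $T=e^{\lambda s}$.

We use two known results. The first is the theorem of Kamin and V\'azquez \cite{KV88}: if $U_0\ge0$ is admissible and has mass $M$, then
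\begin{equation}\label{eq:KV}
t^{N/\lambda}\|S(t)U_0-\Ba_M(t)\|_\infty\to0\quad\text{as }t\to\infty .
\end{equation}
The second is the interior gradient estimate \cite[Chapter VIII]{DiB93}: if $u$ is a solution with $|u|\le H$ in $\R^N\times[1/2,2]$, then $\Lip u(1)\le C(N,p,H)$.

\begin{lem}\label{lem:asymptotics}
Let $u_0$ be admissible with mass $M_*$, and let $u(t)=S(t)u_0$. Then $\Lip u^T(1)$ stays bounded and $\|u^T(1)-\Ba(1)\|_2\to0$ as $T\to\infty$. Moreover, for every $w_*>0$ and all sufficiently large $T$,
\[
\spt u^T(t)\subset\overline B_{1+w_*}\quad\text{for }0\le t\le1 .
\]
\end{lem}

\begin{proof}
For large $M'$ we have $|u_0|\le\Ba_{M'}(1)$, and so $|u(t)|\le\Ba_{M'}(t+1)$. Hence for $T\ge1$ the functions $u^T$ are uniformly bounded in $\R^N\times[1/2,2]$, and their supports lie in a fixed ball. This proves the Lipschitz bound. The same bound on the supports shows that \eqref{eq:KV} implies $\|S(t)U_0-\Ba_M(t)\|_1\to0$.

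Next we treat the sign changes. By comparison,
\[
u_\pm(t)\le S(t-t_0)\big(u_\pm(t_0)\big)\quad\text{for }t\ge t_0 .
\]
Thus the masses $M_\pm(t)$ of $u_\pm(t)$ decrease to some limits $M_\pm$. The $L^1$ distance between the two sides of the last inequality is at most $M_\pm(t_0)-M_\pm$. By \eqref{eq:KV}, the right-hand side approaches $\Ba_{M_\pm(t_0)}(t)$ in $L^1$, since a fixed time shift is negligible as $t\to\infty$. Therefore
\[
\limsup_{t\to\infty}\|u_\pm(t)-\Ba_{M_\pm}(t)\|_1\le2\big(M_\pm(t_0)-M_\pm\big),
\]
and the right-hand side tends to zero as $t_0\to\infty$. Now $\min(u_+,u_-)=0$, whereas $\min(\Ba_{M_+},\Ba_{M_-})$ has mass $\min(M_+,M_-)$. Since $M_+-M_-=M_*$, we must have $M_-=0$ and $M_+=M_*$.

It follows that $v(s)\to V$ in $L^1$ as $s\to\infty$. By the Lipschitz bound, the convergence also holds in $L^\infty$ and $L^2$. We apply Lemma \ref{lem:support} from a time so late that $b\le\min\{w_*,1/(4N)\}$. It shows that $\spt v(s)\subset\overline B_{1+w_*}$ for all large $s$. In other words, there is $t_1$ such that $u(t)$ is supported in the closed ball of radius $(1+w_*)t^{1/\lambda}$ for $t\ge t_1$. For $t\le t_1$ the support of $u(t)$ lies in a fixed ball. The last claim follows.
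\end{proof}

\begin{thm}\label{thm:dense}
Let $p>2$ and $N\ge1$. Let $u_0$ be admissible with mass $M\ne0$, and let $n\in\mathbb N$ and $\varepsilon>0$. Then there are $\rho\in C_0^\infty(\R^N\setminus\overline B_{1/\varepsilon})$ and $T_0>0$ such that $\|\rho\|_1+\|\rho\|_{C^n}\le\varepsilon$ and
\[
S(t)(u_0+\rho)=\Ba_M(t)\quad\text{for all }t\ge T_0 .
\]
In particular, the functions in $C_0^\infty(\R^N)$ whose solutions become $\Ba_M$ in finite time are dense among the functions of mass $M$ in $L^1(\R^N)$.
\end{thm}

\begin{proof}
Because of the symmetry $u\mapsto\mu u(x,|\mu|^{p-2}t)$, we may assume that $M=M_*$. We may also assume that $n\ge2$ and $\varepsilon<1$. Let $u(t)=S(t)u_0$, and let $\Lambda\geq1$ be an upper bound for $\Lip u^T(1)$ for large $T$. Take $\delta_*$ and $w_*$ from Theorem \ref{thm:local}, applied with $\varepsilon':=\varepsilon/(1+|B_2|)$ in place of $\varepsilon$.

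By Lemma \ref{lem:asymptotics}, there is $T>\varepsilon^{-\lambda}$ such that $u^T$ satisfies the assumptions of Theorem \ref{thm:local} with $t_*=0$. We obtain $\rho'\in C_0^\infty(B_2\setminus\overline B_1)$ such that $\|\rho'\|_{C^n}\le\varepsilon'$ and
\[
S(t)(u^T(0)+\rho')=\Ba(t)\quad\text{for }t\ge2 .
\]
Set $\rho(x):=T^{-N/\lambda}\rho'(T^{-1/\lambda}x)$. Then $\|\rho\|_1=\|\rho'\|_1\le|B_2|\varepsilon'$ and $\|\rho\|_{C^n}\le\varepsilon'$. Scaling back gives the claim with $T_0=2T$. The last statement follows because the functions in $C_0^\infty(\R^N)$ of mass $M$ are dense among the integrable functions of mass $M$.
\end{proof}

Mass is conserved, so the function $\rho$ in Theorem \ref{thm:dense} has zero mass, and it changes sign unless it vanishes. To obtain non-negative examples, we use that constants can be added to solutions.

\begin{thm}\label{thm:backward}
Let $p>2$ and $N\ge1$. Let $\Omega\subset\R^N$ be a non-empty open set and let $T>0$. Then there are two non-negative solutions $u$ and $\tilde u$ to \eqref{eq:main} with initial values in $C_0^\infty(\Omega)$ such that
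\[
u(t)\ne\tilde u(t)\quad\text{for }0\le t<T,\qquad u(t)=\tilde u(t)\quad\text{for }t\ge T .
\]
For $0\le t\le T$, both are supported in a fixed compact subset of $\Omega$.
\end{thm}

\begin{proof}
Take two different functions in $C_0^\infty(\R^N)$ with the same non-zero mass, and apply Theorem \ref{thm:dense} to both with a small $\varepsilon$. We obtain $U_0\ne\tilde U_0$ in $C_0^\infty(\R^N)$ whose solutions $U$ and $\tilde U$ agree for large times. By continuity and forward uniqueness, the set of times at which they agree is an interval $[T_1,\infty)$ with $T_1>0$.

Choose $R$ and $H$ such that $|U|,|\tilde U|\le H$ and both solutions are supported in $B_R$ for $t\le T_1$. Choose $d$ such that $c_1d^pH^{2-p}\ge T_1$. Let $P_0\in C_0^\infty(\R^N)$ satisfy $0\le P_0\le H$ and $P_0=H$ in $B_{R+d}$. By Lemma \ref{lem:basic}(iii), $S(t)P_0=H$ in $B_R$ for $t\le T_1$. By Lemma \ref{lem:basic}(iv), the solutions with the non-negative initial values $P_0+U_0$ and $P_0+\tilde U_0$ are therefore
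\[
S(t)P_0+U(t)\qquad\text{and}\qquad S(t)P_0+\tilde U(t)\qquad\text{for }0\le t\le T_1 .
\]
They are different for $t<T_1$ and equal at $t=T_1$. By forward uniqueness, they remain equal afterwards.

Finally, fix $x_0\in\Omega$ and apply the symmetry $u\mapsto\mu u(k(x-x_0),\mu^{p-2}k^pt)$ to both solutions. We first choose $k$ so large that the supports up to the merging time fit in a compact subset of $\Omega$. We then choose $\mu>0$ so that $\mu^{p-2}k^pT=T_1$.
\end{proof}

The solutions in Theorem \ref{thm:backward} vanish near $\partial\Omega\times[0,T]$. Hence backward uniqueness fails for the Cauchy problem, and also for the homogeneous Dirichlet and Neumann problems in every domain.

\begin{cor}\label{cor:pme}
Let $m>1$ and $T>0$. The porous medium equation
\[
\partial_tU=\partial_x^2\big(|U|^{m-1}U\big)\quad\text{in }\R\times(0,T)
\]
has two bounded, compactly supported weak solutions with $|U|^{m-1}U\in L^2(0,T;H^1(\R))$ that have different initial values in $C_0^\infty(\R)$ and coincide at time $T$.
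\end{cor}

\begin{proof}
Apply Theorem \ref{thm:backward} with $N=1$ and $p=m+1$, and let $U:=\partial_xu$ and $\tilde U:=\partial_x\tilde u$. Then $\partial_x(|U|^{m-1}U)=\partial_tu\in L^2$. Differentiating this identity in $x$ gives the equation for $U$, and the same holds for $\tilde U$. The initial values are different because $u(0)$ and $\tilde u(0)$ are different and compactly supported.
\end{proof}

\begin{rem}
The solutions in Corollary \ref{cor:pme} change sign. Constants cannot be added to solutions of the porous medium equation, and our argument does not decide whether backward uniqueness holds for its non-negative solutions.
\end{rem}

\end{document}
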